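# Dynamic ordered dictionaries with a nearly optimal time–space trade-off

Claude

*Autonomous unpublished manuscript*

**Abstract.** A dynamic dictionary on n keys from a polynomial universe that wastes only R < n bits needs Ω(log(n/R)) time per operation. We match this bound up to a factor log log(n/R) for n^{1−ε} ≤ R ≤ n/log n, and exactly for R = n/log^c n with constant c ≥ 1. Our structure also supports predecessor queries, and supports rank and select at their unavoidable additive cost. For time-optimal dynamic rank/select, it lowers the redundancy from n/2^{(log n)^{1/3−o(1)}} to n/2^{log n/(log log n)²}. No structure can beat n/2^{O(log n/log log n)}.

## 1. Introduction

An *ordered dictionary* maintains a set $S\subseteq[U]=\{0,\dots,U-1\}$ under insert, delete, rank and select. Let $n=|S|\le U/2$. We use the word RAM with $w=\Theta(\log U)$-bit words. A structure that occupies a prefix of memory of $\log\binom Un+R$ bits has *redundancy* $R$.

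**Known lower bounds.** Rank and select need $\Omega(\log_w n)$ time regardless of space [5, 12]. Redundancy $R<n$ forces $\Omega(\log(n/R))$ expected amortized time, even for membership. Li, Liang, Yu and Zhou [9] showed this for $U=n^{1+\Theta(1)}$. D'Ambrosio [3] repaired a step of their argument and proved the bound for $U\ge n^8$.

**Known upper bounds.**

- Pibiri and Venturini [13] achieve $R=O(n)$.
- Domingues [4] achieves $R=O(n\log^{(k)}w)$ in deterministic worst-case time $O(k+\log_wn)$. He asks for the optimal trade-off when $R=o(n)$, and for a deterministic structure with $R=o(n)$.
- Kuszmaul, Liang and Zhou [7] achieve $R=O(nw/2^{(\log_wn)^{1/3}})+\operatorname{polylog}U$ in optimal expected amortized time. Given free lookup tables, they reach $R=O(w)$ with update time $O(\log^3n)$. They leave open whether their bounds are optimal. They also pose succinct dynamic predecessor search, where the best redundancy is $O(n)$.
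- For membership alone, the lower bound was matched only for $R\ge n/\operatorname{polylog}n$ [10].

**Results.** Our construction has three variants, with the following time functions.

- **(a)** Randomized: $t(x)=\log x\cdot\log\log x$.
- **(b)** Randomized, for $x=w^{O(1)}$: $t(x)=\log x$.
- **(c)** Deterministic: $t(x)=\log^3x$.

Each uses $A(x)$ bits of lookup tables and scratch space, independent of $S$. Here $A(x)=x^{O(1)}2^{O(\sqrt w)}$ in (a) and (b), and $A(x)=x^{O(1)}$ in (c). The tables are built in time $A(x)^{O(1)}$.

All running times are amortized. In (a) and (b) they are expectations for any operation sequence fixed in advance. Correctness and space bounds hold with certainty.

**Theorem 1.** For $w\le D\le U$ there is an ordered dictionary with operation time $O(\log_wn+t(D))$ that occupies at most
$$\log\binom Un+\frac nD+A(D)\ \text{ bits},$$
where $n$ is the current size. If the only queries are membership, predecessor and successor, the time in (a) and (b) is $O(t(D))$.

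**Theorem 2.** Let $U$ be a power of two and $w\le B\le U$. A set of $n\le B$ keys can be maintained in $\log\binom Un+O(w)$ bits with operation time $O(t(B))$, not counting $A(B)$ bits of tables and scratch space.

For $U=n^{1+\Theta(1)}$, the term $A(D)$ is negligible whenever $D\le n^{\varepsilon}$ for a small constant $\varepsilon>0$. This gives the following comparison.

| Quantity | Previous | This paper | Lower bound |
|---|---|---|---|
| $R$ for time-optimal rank/select | $n/2^{(\log n)^{1/3-o(1)}}$ | $O(n/2^{\log n/(\log\log n)^2})$ | $n/2^{O(\log n/\log\log n)}$ |
| $R$ for predecessor in time $O(\log\log n)$ | $O(n)$ | $n/\log^cn$, any constant $c$ | $n/\log^{O(1)}n$ |
| Time for $R=O(w)$, tables free | $O(\log^3n)$ | $O(\log n\log\log n)$ | $\Omega(\log n)$ |

In this regime, variant (c) gives a deterministic structure with $R=o(n)$ and optimal amortized time.

Three things remain open: removing the factor $\log\log D$ in (a), making the bounds worst-case, and finding the exact trade-off when $n/R=w^{o(1)}$.

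**Main idea.** Following Pătraşcu [11], we entropy-code a binary tree, so that each subtree becomes a string of variable length. These strings must be packed with no gaps and no stored pointers. Earlier dynamic structures [7, 8] pack two strings at a time. They pay a logarithmic number of moves on each of logarithmically many levels, and another logarithmic factor to locate each moved word.

We write the lengths in a mixed radix and add them digit by digit, with carries. A digit of weight $g$ changes in only an $O(1/g)$ fraction of the updates. We can therefore afford to add that digit across $g^{\Omega(1)}$ subtrees at once. Each digit then costs $O(1)$ moves per tree level, and doubly logarithmically many digits suffice.

To locate words quickly, every adder works in an array at a fixed address. The unused part of that array holds data that is unlikely to be requested.

## 2. Tools

Logarithms are binary. We assume $w$ is large, and may enlarge it by a constant factor. A *tape* is an array that can grow or shrink at its end, as in [8]. We use three published results.

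- **Adapters [8].** There are bijections $[l_1]\sqcup[l_2]\to[l_1+l_2]$, computable deterministically in time polynomial in $l_1+l_2$, such that changing $l_1$ or $l_2$ by one changes $O(\log(l_1+l_2+2))$ values.
- **Ordered sets and partial sums [12, 2].** In $O(s)$ words and deterministic time $O(1+\log_ws)$, one can maintain $s$ keys with rank and select. The same bounds hold for a list of $s$ counters with prefix sums, search, unit updates, and splitting and merging of entries.
- **Predecessor search [14].** With dynamic hashing, a y-fast trie uses linear space and $O(\log w)$ expected amortized time.

We also need matchings that change little when their input changes. Such matchings were studied by Berger et al. [1]. The following simple version suffices.

**Lemma 3.** Order all (item, slot) pairs of a finite universe uniformly at random. For an item set $I$ and a slot set $J$, let $M(I,J)$ be the greedy matching in this order. It saturates the smaller side. For fixed sets of size at most $L$, where $L\geq 2$,
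$$\mathbb E\,|M(I,J)\triangle M(I',J')|=O\big((|I\triangle I'|+|J\triangle J'|)\log L\big).$$

*Proof.* By symmetry and the triangle inequality, it suffices to add one item. Run the two greedy processes together. At every moment they share free items $I_0$ and free slots $J_0$, and differ in one special vertex. This vertex is either an item free only in the second run, or a slot free only in the first.

Call a pair live if both its ends are free in one of the runs. No live pair has been scanned yet, so the next live pair is uniform among them. If it avoids the special vertex, both runs take it. Otherwise exactly one run takes it, and its other end becomes special.

The latter event has probability $1/(|I_0|+1)$ when the special vertex is an item, and $1/(|J_0|+1)$ when it is a slot. Between two steps of the first kind, $|I_0|$ decreases. Between two steps of the second kind, $|J_0|$ decreases. So the expected number of differing pairs is at most two harmonic sums. ∎

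## 3. Reduction to bounded sets

Define
$$\Phi_\lambda(V,n)=V\log(1+\lambda)+n\log(1/\lambda).$$
For fixed $\lambda$ this is additive in $(V,n)$. At $\lambda=n/(V-n)$ it equals $V$ times the binary entropy of $n/V$, and is thus at most $\log\binom Vn+\log(V+1)$.

**Proposition 4.** Let $w\le B\le2^w$, and let $V\le2^w$ be a power of two. A set of $n\le B$ keys from $[V]$ can be maintained with operation time $O(t(B))$ on one tape of at most
$$\inf_{0<\lambda\le1}\Phi_\lambda(V,n)+O(w)\ \text{ bits}.$$
The $A(B)$ bits of tables and scratch space can be shared by all instances.

Theorem 2 follows immediately.

*Proof of Theorem 1.* Take $B=CD^2w^4$ for a large constant $C$. By the usual splitting and merging, keep $[U]$ partitioned into intervals holding between $B/4$ and $B$ keys each, or into a single interval holding fewer. Each split or merge is charged to $\Omega(B)$ updates.

Cut each interval into $O(w)$ pieces whose lengths are powers of two, and apply Proposition 4 to each piece. A binary tree of counts over the pieces of an interval costs $O(\log w)$ time. Index the intervals with the structures of [12, 2]. If rank and select are not needed, use a y-fast trie instead.

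There are $O(w(1+n/B))$ tapes of $O(B)$ words each. Cut each tape into segments of $\lceil\sqrt B\rceil$ words, with at most two spare segments, and list them in a directory. Keep all segments contiguous by moving the last one into any gap.

Directories and indexes occupy a prefix of memory. Rebuild this prefix, moving any segments in its way, when the number of intervals changes by a constant factor. The total overhead is
$$O\big(w^2\sqrt B\,(1+n/B)\big)\le n/D+D^{O(1)}\ \text{ bits}.$$
Finally, sum the bounds of Proposition 4 using the common value $\lambda=n/(U-n)\le1$. ∎

The rest of the paper proves Proposition 4. Section 4 encodes the set, and Section 5 packs the encoding.

## 4. The encoding

Assume $n\ge1$. The infimum in Proposition 4 is attained at $\lambda^*=\min\{1,n/(V-n)\}$.

Maintain a power of two $\bar n\in[n,8n]$. When this fails, reset $\bar n\in[2n,4n)$ and rebuild in scratch space by reinserting all keys. This multiplies the amortized time by a constant. Put $p=\bar n/V$, so that
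$$p/8\le\lambda^*\le2p.$$
All tables below are prepared for each of the $O(w^2)$ pairs $(V,\bar n)$.

### 4.1 Cells, buckets and heavy keys

We fix first a parameter $\kappa=w^{O(1)}$ and then a constant $\gamma$, both sufficiently large.

Let $\ell\ge0$ be the largest integer with $2^\ell p\le w^{-\gamma}$, or $0$ if there is none. Cut $[V]$ into *cells* of width $2^\ell$. Let $\mathcal T$ be the complete binary tree over the cells. It has depth $O(\log B)$ and at most $1/\epsilon$ nodes, where
$$\epsilon=1/(32Bw^\gamma).$$
For a node $v$, write $v_0,v_1$ for its children, $V_v$ for the width of its interval, and $|v|$ for the number of nodes in its subtree.

If $\bar n\ge w^3$, the *buckets* are the nodes whose width $\beta$ satisfies $w^3\le p\beta<2w^3$. Otherwise there are no buckets.

A bucket becomes *heavy* when it reaches $2\kappa$ keys, and stops being heavy when it drops to $\kappa$. Keys in heavy buckets are heavy, and all other keys are *light*. Their numbers are $n_H$ and $n_L$. A change of status transfers $O(\kappa)$ keys and is charged to the preceding $\kappa$ updates.

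Heavy keys are kept on an *auxiliary tape*. This tape stores objects whose sizes are powers of two, without gaps, in order of decreasing size. The smallest objects, called *frames*, have $\Theta(w^2)$ words. To add or remove an object of $x$ words, move $O(x)$ words within its size class and within each smaller class, and repair pointers using back pointers.

The auxiliary tape contains an explicit trie formed by the root paths of the heavy buckets, with one frame per node. Each trie node records the number of heavy keys below it. The root also records the boundaries of the size classes.

Each heavy bucket is partitioned into intervals holding between $w^4$ and $4w^4$ keys. These intervals are indexed by a balanced tree with counts, with one frame per node. An interval stores its keys as offsets from its left end, in a balanced search tree with $O(\log w)$-bit pointers and subtree sizes. That tree is a gap-free array, cut into frames, with at most two spare frames and a directory of $O(1)$ frames.

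Operations on heavy keys take $O(\log B)$ amortized time and change the tape length by $O(1)$ words, amortized. By concavity of the logarithm, the space is at most
$$n_H\big(\log(\beta/\kappa)+O(\log w)\big),$$
with an absolute implied constant. Since $\beta<4w^3/\lambda^*$, we can fix $\kappa$ so that the heavy keys take at most
$$n_H\log(1/\lambda^*)\ \text{ bits}.\tag{1}$$

From now on, $n_v$ denotes the number of light keys below $v$. Its admissible range is $0\le n_v\le\nu_v$. Strictly above the buckets, $\nu_v=\nu_{v_0}+\nu_{v_1}$. For all other nodes, $\nu_v=\min\{V_v,2\kappa\}$.

### 4.2 Coding a cell

Let $c_0=\lceil\log B/\log w\rceil$.

**Lemma 5.** A cell with $c\le2\kappa$ keys can be represented by an integer in $[N(c)]$, where
$$\binom{2^\ell}c\le N(c)\le e^\epsilon\binom{2^\ell}c\quad(c\le c_0),\qquad N(c)=2^{c(\ell+b)}\quad(c>c_0),$$
and $b=O(\log\kappa)$. An operation takes $O(\log B)$ time and accesses $O(\log B)$ fields of $O(\ell+\log B)$ bits.

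*Proof.* For $c>c_0$, use a balanced search tree with subtree sizes, stored in a gap-free array.

For $c\le c_0$, we decode and re-encode the whole cell, using enumerative coding with rounded coefficients (cf. [6]). Let $M=\Theta(w^2/\epsilon)$ be a sufficiently large power of two.

If $2^\ell>M$, store the low $\ell-\log M$ bits of the keys verbatim, in key order. Replace the high parts $y_1\le\dots\le y_c$ by the set $\{y_i+i\}\subseteq[M+c]$. This increases the number of possibilities by a factor $e^{O(c^2/M)}\le e^{\epsilon/2}$. In all cases it remains to encode a set $x_1<\dots<x_c$ from a universe of size $M'\le2M$.

Put $C(x,0)=1$ and $C(0,i)=0$ for $i\geq 1$. Let $C(x+1,i)$ be $C(x,i)+C(x,i-1)$, rounded up to $O(\log B)$ significant bits. Choose the precision so that $C(x,i)\le e^{\epsilon/2}\binom xi$ for all $x\le M'$.

Encode the set as $\sum_iC(x_i,i)$. By induction on $i$,
$$\sum_{j\le i}C(x_j,j)<C(x_i+1,i).$$
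So the code is below $C(M',c)$, and $x_i$ is the largest $x$ for which $C(x,i)$ is at most the $i$-th partial sum. This depends only on the length and the leading $O(\log B)$ bits of that sum, so a table finds $x_i$. Adding or subtracting $C(x_i,i)$ also affects only the leading $O(\log B)$ bits. Encoding and decoding therefore take $O(c+1)$ time. ∎

Fix $\gamma$ so that $15\cdot2^bw^{-\gamma}\le w^{-\gamma/2-1}$.

### 4.3 Layers and regions

We partition the internal levels of $\mathcal T$ into *layers* of consecutive levels. A connected component of a layer is a *region*. The nodes immediately below a region are its *children*.

**Upper layers.** These exist only in variant (a), and only if there are buckets. Let $h$ be the height of the root above the buckets. While $h\ge C_0\log w$, let $H$ be the largest power of two with $H\le h/121$. Make the next $H$ levels a layer, and replace $h$ by $h-H$. There are $O(\log\log B)$ upper layers.

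A region in such a layer has $d=2^H$ children. Each child spans $\mu$ buckets, where $d^{120}\le\mu\le d^{242}$. Choose the constant $C_0$ so that $d\ge\kappa w^4$ always holds.

The layer's mixed radix is defined by
$$h_k=\min\{H,2^{\lfloor k/8\rfloor}\},\qquad d_k=2^{h_k},\qquad g_0=1,\qquad g_{k+1}=g_kd_k.$$
Let $K$ be the largest index with $g_{K+1}\le\mu/d^{12}$, and put
$$P=g_{K+1},\qquad W=d^5P,\qquad \Pi=d^{40}.$$
Directly from these definitions,
$$g_k\ge(d_k/2)^8,\qquad d_{k+1}\le d_k^2,\qquad h_K=H,\qquad K=O(\log H),\qquad \mu/d^{13}<P\le\mu/d^{12}.\tag{2}$$

**Lower layers.** Cut the remaining levels into as few layers of height at most $\log f$ as possible. In (a) and (b), $f$ is the largest power of two not exceeding $w^{1/3}$. Only $O(\log w)$ levels remain there, so there are $O(1)$ lower layers. In (c), $f=2$.

### 4.4 Weights

We deliberately reserve extra bits for unusual sets. Give each internal node a *penalty*, which depends on the counts $n_0,n_1$ of its children. With $n'=n_0+n_1$,
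$$\pi_v(n_0,n_1)=\begin{cases}\max\{0,\;w^2-\min(n',\beta-n')\}&\text{if $v$ is a bucket},\\ \min\{\Pi,\;\max(0,|n_0-n_1|-P)\}&\text{if $v$ is in an upper layer},\\0&\text{otherwise.}\end{cases}$$
The first penalty pads nearly empty and nearly full buckets. The second will pay for explicit pointers in unbalanced regions.

For a cell let $N_v=N$. For an internal node, sum over admissible counts:
$$N_v(i)=\sum_{n_0+n_1=i}2^{\pi_v(n_0,n_1)}N_{v_0}(n_0)N_{v_1}(n_1)\qquad(0\le i\le\nu_v).$$
The next lemma shows that all the penalties together cost only $O(1)$ bits over $\Phi_{\lambda^*}$.

**Lemma 6.**

1. $\log N_v(i+1)-\log N_v(i)=\ell\pm O(\log B)$ for $0\le i<\nu_v$.
2. $\log N_{\rm root}(i)\le\Phi_{\lambda^*}(V,i)+O(1)$ for every admissible $i$.

*Proof.* (1) For a cell and $c\le c_0+1$, we have $\log N(c)=c\ell\pm O(c_0\log w)$. For larger $c$, the increment is $\ell+b$. This proves the claim for cells.

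At an internal node, every split of $i$ is adjacent to one or two splits of $i+1$, and conversely. Adjacent splits have penalties differing by at most one. So the error term grows by at most 2 per level.

(2) Put
$$\zeta_v(\lambda)=(1+\lambda)^{-V_v}\sum_iN_v(i)\lambda^i.$$
We prove bottom-up that $\zeta_v(\lambda)\le e^{2\epsilon|v|}$. For a node at depth $j$, we prove this whenever $|\ln(\lambda/\lambda^*)|\le j/w$. For nodes strictly below a bucket, we allow $j/w+1$ instead. Throughout these ranges, $\lambda=\Theta(p)$ and $\lambda\le15p$.

*Cells.* Terms with $c>c_0$ exist only if $\ell\ge1$, and then $2^\ell p\le w^{-\gamma}$. Hence
$$\zeta_v(\lambda)\le e^\epsilon+\sum_{c>c_0}\big(w^{-\gamma/2-1}\big)^c\le e^\epsilon+\frac2{Bw^{\gamma+1}}\le e^{2\epsilon}.$$

*Internal nodes.* Let $Z=e^{2\epsilon(|v|-1)}$. The terms with zero penalty contribute at most $Z$. It suffices to show that the other terms contribute at most $2\epsilon Z$.

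At a bucket, use
$$\mathbf 1[i<w^2]\le e^{w^2-i},\qquad \mathbf 1[i>\beta-w^2]\le e^{w^2-\beta+i}.$$
The penalized terms then contribute at most
$$(2e)^{w^2}Z\left[\Big(\frac{1+\lambda/e}{1+\lambda}\Big)^\beta+\Big(\frac{1+e\lambda}{e(1+\lambda)}\Big)^\beta\right]=Z\,e^{O(w^2)-\Omega(w^3)}\le\epsilon Z.$$

In an upper layer, let $\tau=1/(d\sqrt\mu)\le1/w$. Use $\mathbf 1[n_0-n_1>P]\le e^{\tau(n_0-n_1-P)}$ and its mirror image. The penalized terms contribute at most
$$2^{\Pi+1}e^{-\tau P}Z\left(\frac{(1+\lambda e^\tau)(1+\lambda e^{-\tau})}{(1+\lambda)^2}\right)^{V_v/2}\le2^{\Pi+1}Z\,e^{-\tau P+\lambda V_v\tau^2}.$$
Here $\lambda V_v\le30w^3d\mu\le\tau^{-2}$ and $\tau P\ge\sqrt\mu/d^{14}\ge d^{46}$. Since $\Pi=d^{40}$, this is again at most $\epsilon Z$.

At the root we obtain $\zeta_{\rm root}(\lambda^*)\le e^2$, which gives (2). ∎

### 4.5 Labels, lengths and records

Let $s_v$ be the sum of the actual penalties of all upper-layer nodes in the subtree of $v$.

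The *label* of $v$ is $(n_v,s_v)$. If $v$ lies in a lower region, its label also lists the counts of those children of the region that lie below $v$. The label of a node is determined by the labels of its two children. We consider only labels that can occur.

A *class* at $v$ is a pair of labels for $v_0$ and $v_1$. The number of classes is at most some $\Gamma=B^{O(1)}2^{O(f\log w)}$.

We measure lengths in *units* of $u$ bits. If $\ell\ge\sqrt{w\log B}$, put $u=\ell$ and $\iota=1$. Otherwise put $u=w$ and $\iota=0$. With $\eta=\sqrt{(\log B)/w}$, we have in both cases
$$u\ge\max\{\ell,\sqrt w,\log B\},\qquad \big(\ell\pm O(\log B)\big)/u=\iota\pm O(\eta).\tag{3}$$

Fix a constant integer $a\ge 1$ with $\Gamma2^{-au}\le\epsilon$. Choose $\theta$ uniformly from $\{0,\frac1w,\dots,\frac{w-1}w\}$, or put $\theta=0$ in variant (c). Define
$$y_v=\frac{\log N_v(n_v)-s_v}u,\qquad m_v=\max\{0,\lfloor y_v-a-\theta\rfloor\},\qquad \rho_v=m_v-m_{v_0}-m_{v_1}.$$

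By the definition of $N_v$, we have $y_v\ge y_{v_0}+y_{v_1}\ge0$. The map from $y$ to $m$ is monotone and superadditive on $[0,\infty)$, so $\rho_v\ge0$. By Lemma 6(1), an update changes each $m_v$ by $O(1)$.

The next lemma is a form of Pătraşcu's spillover representation [11].

**Lemma 7.** There is a constant $F\ge2$ for which we can assign:

- to every node, a *spill* of $O(u)$ bits;
- to every cell, a tape of $m_v$ units;
- to every internal node, a *record* of $\min\{\rho_v,F\}$ units.

The tape and spill of a cell are the low and high parts of its code. The label and spill of an internal node determine its class. Together with the record, they determine the spills of its children. This decoding and its inverse take $O(1)$ time.

*Proof.* The spill of a node with label $\phi$ will lie in a range $[Q_v(\phi)]$. We maintain, for each count $i$,
$$\sum_{\phi:\ n_v=i}Q_v(\phi)\,2^{um_v+s_v}\le e^{2\epsilon|v|}N_v(i).\tag{4}$$
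Whenever $m_v>0$, the definition of $m_v$ gives
$$2^{um_v+s_v}\le2^{-au}N_v(n_v).\tag{5}$$
For a cell, take $Q_v=\lceil N(n_v)/2^{um_v}\rceil$. Then (4) follows from (5), or is trivial if $m_v=0$.

At an internal node with class $(\phi_0,\phi_1)$, combine the two spills into an integer below $Q_{v_0}(\phi_0)Q_{v_1}(\phi_1)$. Its low $\rho_v$ units form the record. Its high part lies in a range of size
$$\big\lceil Q_{v_0}(\phi_0)Q_{v_1}(\phi_1)/2^{u\rho_v}\big\rceil.$$

Let $\Sigma$ be the total size of these ranges over the classes that produce the label $\phi$. Round each size up to a multiple of $\max\{1,\lfloor\epsilon\Sigma/\Gamma\rfloor\}$, and concatenate the ranges to form $[Q_v(\phi)]$. A division and a table with $O(\Gamma/\epsilon)$ entries now recover the class from the spill.

Without ceilings and rounding, the left side of (4) is at most $e^{2\epsilon(|v|-1)}N_v(i)$. This follows by induction, because $s_v-s_{v_0}-s_{v_1}\le\pi_v$. A ceiling matters only if $\rho_v>0$, so by (5) the ceilings add at most $\epsilon N_v(i)$. The rounding costs a factor of at most $1+\epsilon$. This proves (4).

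Finally, (4) gives $Q_v(\phi)\le e^22^{(a+2)u}$. The combined integer thus has at most $F=2a+6$ units, and longer records can be truncated. ∎

We will use three consequences. First, by Lemma 6(2),
$$um_{\rm root}+s_{\rm root}\le\Phi_{\lambda^*}(V,n_L)+O(1).\tag{6}$$

Second, every child $j$ of an upper region satisfies
$$\mu\le m_j\le d\mu.\tag{7}$$
For the lower bound, each bucket $v$ has $N_v(n_v)\ge2^{\pi_v}\binom\beta{n_v}\ge2^{w^2}$, so $m_v\ge1$. For the upper bound, Lemma 6(1) gives $\log N_j(n_j)\le w^2\mu+O(w\kappa\mu)$.

Third, call an upper region with top node $z$ *regular* if $s_z<\Pi$. Every node of a regular region has $|n_{v_0}-n_{v_1}|<P+\Pi\le2P$. By induction down the region, each child has $|n_j-n_z/d|<2P$. Lemma 6(1) then gives
$$|m_j-m_{j'}|=O(P)\quad\text{for all children $j,j'$ of a regular region.}\tag{8}$$

## 5. Packing the encoding

Each region with top node $z$ owns a tape of $m_z$ units. This tape must hold the records of the region and the tapes of its children, whose total length is at most $m_z$.

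A *layout* is an injection of these units into $[m_z]$. Our layouts depend only on the labels of the region's nodes and children, and on random bits drawn independently for each layer.

Only the topmost tape, called the *main tape*, exists physically. To read a unit of another tape, we *translate* its position through the layouts above it.

**Queries.** A query walks down $\mathcal T$ using Lemma 7, and simultaneously walks down the trie of heavy keys. It thereby knows the number of keys below each node on its path and below each sibling. Rank and select thus reduce to one cell or one heavy bucket.

**Updates.** An update of a light key first makes the same walk. It computes the changes to the cell, and the new labels, spills and records on the path.

It then builds, bottom-up, a list of writes for each tape on the path. The list for a region consists of three parts:

1. the units whose positions differ between the old and new layouts;
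2. the child's list, translated by the new layout;
3. the new records.

Later writes override earlier ones. Only the topmost list is executed, and only at the end. All reads therefore see the consistent old state.

The *own work* of a region is the time needed to produce parts 1 and 3, counting each access to the region's own tape as one step.

### 5.1 Lower regions

**Lemma 8.** Lower regions have layouts with $O(1)$ translation time and $O(\log B)$ expected own work. In variant (c) these bounds are deterministic.

*Proof.* In (c), combine the two child tapes by a tabulated adapter, and put the record after them.

In (a) and (b), name each unit by its node and index, and match the units to $[m_z]$ by Lemma 3. Here $m_z=w^{O(1)}$. The label of $z$ determines the layout. We tabulate every layout, and the differences between every pair of layouts.

Consider an insertion; a deletion is its reverse. The number of slots and the length of one child tape change by $O(1)$. It remains to count the records whose lengths change.

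Put $t_v=\lfloor y_v-a-\theta\rfloor$. In lower layers $s_v=0$. So by (3), on the update path, $t_v$ grows by exactly $\iota$ except with probability $O(\eta)$.

Suppose this happens both for $v$ and for its child $v'$ on the path. Then $\rho_v$ can change only if $t_v\ge0>t_{v'}$ before the insertion. This occurs at most once, since $t_v$ is monotone along the path.

The item and slot sets therefore change by $O(1+\eta\log f)$ elements in expectation. By Lemma 3, the expected number of moves is
$$O(\log w+\eta\log^2w)=O(\log B).\qquad∎$$

### 5.2 The layout of an upper region

Fix an upper region with top node $z$ and children $j\in[d]$. Measure heights so that the children have height 0 and $z$ has height $H$. A *$k$-chunk* is a sequence of $g_k$ units. A *page* is a $(K+1)$-chunk, that is, $P$ units.

**Step 1: move rarely requested units to the ends.** Choose an integer $\xi$ uniformly from $[W,\mu/2)$. Permute each child tape as follows.

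- Swap the range $[0,W)$ with the range $[\xi+W,\xi+2W)$.
- Swap each position $x\in[m_j-W,m_j)$ with $\xi+(x\bmod W)$.

The four ranges involved are disjoint by (2) and (7). Every position outside $[\xi,\xi+2W)$ is sent into $[W,m_j-W)$. The remaining steps refer to the permuted tapes.

**Step 2: the header.** Choose $r_j$ independently and uniformly from $d^4P+[P]$. The first $r_j\le W$ units of child $j$ are called *fillers*. The region's tape begins with a *header* of $\sum_jr_j$ positions, each of which is the *home* of one filler.

For each node $v$ of the region, and for each child, put
$$\tilde m_v=m_v-\sum_{j\text{ in the subtree of }v}r_j,\qquad q_k(v)=\lfloor\tilde m_v/g_k\rfloor,\qquad \delta_k(v)=q_k(v)-d_kq_{k+1}(v).$$
Thus $\delta_k(v)\in[d_k]$ is the $k$-th digit of $\tilde m_v$. Moreover $\tilde m_v=\tilde m_{v_0}+\tilde m_{v_1}+\rho_v$, and $\tilde m_v$ is uniform modulo $P$.

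Inside the header, reserve a fixed array of $F$ positions for each node of the region. The node's record occupies the start of this array and *evicts* the fillers whose homes are there.

**Step 3: cut the child tapes.** Cut the remaining $\tilde m_j$ units of child $j$, in order, into $q_{K+1}(j)$ pages followed by *digit lists* $\mathsf D_K(j),\dots,\mathsf D_0(j)$. The list $\mathsf D_k(j)$ consists of $\delta_k(j)$ $k$-chunks.

**Step 4: adders.** There is an *adder* $(v,k)$ for every $0\le k\le K$ and every node $v$ whose height is a positive multiple of $h_k$. Let $\mathcal B_k(v)$ be the set of the $d_k$ descendants $h_k$ levels below $v$. Define the carry
$$X_k(v)=q_{k+1}(v)-\sum_{x\in\mathcal B_k(v)}q_{k+1}(x)\ \ge0.$$

The adder has two output lists:

- a *carry list* $\mathsf C_k(v)$ of $\min\{X_k(v),Fd_k\}$ chunks of size $g_{k+1}$;
- a digit list $\mathsf D_k(v)$ of $\delta_k(v)$ chunks of size $g_k$.

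Its inputs are the following lists, all of which consist of $k$-chunks:

- the digit lists $\mathsf D_k(x)$ for $x\in\mathcal B_k(v)$;
- if $k\ge1$, the carry lists of all adders $(x,k-1)$ with $x$ fewer than $h_k$ levels below $v$, including $x=v$;
- if $k=0$, the list of fillers evicted by the record of $v$.

Every list is the input of exactly one adder, except $\mathsf C_K(z)$ and the lists $\mathsf D_k(z)$.

**Lemma 9.** The number $I$ of input chunks of $(v,k)$ is at most $Fd_k^2$. Its two output lists together have at least $Ig_k$ positions.

*Proof.* The digit inputs have fewer than $d_k^2$ chunks. The other inputs have at most:

- $F$ chunks, if $k=0$;
- $Fd_k$ chunks, if $h_k=h_{k-1}$;
- $(1+\sqrt{d_k})F\sqrt{d_k}$ chunks, if $h_k=2h_{k-1}$.

Each of these is at most $Fd_k^2/2$. Hence $I\le Fd_k^2$.

By telescoping, the non-digit inputs also have at most $q_k(v)-\sum_{x\in\mathcal B_k(v)}q_k(x)$ chunks. For $k=0$ this expression equals $\rho_v$. Adding the digit inputs gives
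$$I\le q_k(v)-d_k\sum_{x\in\mathcal B_k(v)}q_{k+1}(x)=\delta_k(v)+d_kX_k(v).$$
The two bounds together give $I\le\delta_k(v)+d_k\min\{X_k(v),Fd_k\}$, as required. ∎

Reserve in the header a fixed array of $Fd_k^2$ $k$-chunks for each adder. All reserved arrays together take at most $dF+Fd^3P\le d^4P$ positions, so they can be disjoint.

Place the $I$ input chunks in the first $I$ places of the adder's array, using the matching of Lemma 3. This evicts $Ig_k$ fillers. Assign the evicted fillers, in order, to the positions of $\mathsf C_k(v)$ followed by those of $\mathsf D_k(v)$. Leftover list positions hold arbitrary values.

Thus an adder keeps its inputs and passes on evicted fillers in their place. In particular, *locating any unit requires at most one matching*.

**Step 5: the body.** After the header, $\tilde m_z$ positions remain. They consist of $q_{K+1}(z)$ page slots followed by the lists $\mathsf D_K(z),\dots,\mathsf D_0(z)$.

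The pages to be stored are those of the children and those of $\mathsf C_K(z)$. Their number $G$ is at most $q_{K+1}(z)$, by the definition of $X_K(z)$. We use the first $G$ slots.

Page $i$ of child $j$ goes to its *default slot* $id+j$ whenever $id+j<G$. The other pages are matched to the remaining slots of $[G]$ by Lemma 3. This completes the layout.

### 5.3 Translation in an upper region

Given the labels, the matching of an adder $(v,k)$ can be computed in $O(d_k^4)$ time by scanning all pairs in their tabulated order. By (2) and (7), there are $O(d^{15})$ possible pages and slots, so the page matching can be computed in $O(d^{30})$ time.

In a regular region, (8) shows that the children's page counts differ by $O(1)$. Hence all but the last $O(1)$ pages of each child are in their default slots. The matching then involves only $O(d)$ pages, and slots among the last $O(d)$ slots of $[G]$. It can be computed in $O(d^3)$ time.

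For irregular regions we store the answer. When $s_z$ reaches $\Pi$, we create a *page table* of $O(d^{15})$ words that gives the slot of every page. We discard it when $s_z$ falls below $\Pi/2$. The table is one object on the auxiliary tape. It is attached to the explicit trie at $z$, adding the root path of $z$ if necessary.

A table and its trie nodes take at most $\Pi/(2w)\le s_z/w$ bits. Regions in one layer have disjoint subtrees, and there are at most $w$ layers. Therefore
$$\text{all page tables together take at most }s_{\rm root}\text{ bits.}\tag{9}$$

An update changes $s_z$ by $O(w)$. So creating or discarding a table can be charged to $\Omega(\Pi/w)$ updates below $z$, at amortized cost $O(1/w)$ per layer.

Call a permuted position of child $j$ *fast* if it lies in $[W,m_j-W/2)$. A fast position lies in a page. That page is either listed in a page table or is in its default slot. So a fast position is translated in $O(1)$ time, without reading the region's tape. Records are also found in $O(1)$ time, because their positions are fixed.

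**Lemma 10.** A position of a child tape, chosen independently of $\xi$, can be translated in $O(1)$ expected time. The translation makes at most $1/d$ expected reads of the region's tape. This holds for both the old and the new layout of an update.

*Proof.* The position is sent to a fast position unless it lies in $[\xi,\xi+2W)$. This has probability at most $8W/\mu\le8d^{-7}$.

In that case, decode all labels of the region using $O(d)$ reads. For the new layout, replace the labels on the update path. Then compute all list lengths and the one matching needed, using the page table if there is one. This takes $O(d^5)$ time. Multiplying by the probability proves both bounds. ∎

### 5.4 Updating an upper region

**Lemma 11.** The expected own work of an upper region is $O(H\log H)$.

*Proof.* Let $j$ be the child on the update path. For a node $x$ on the path, let $\Delta_k(x)$ be the absolute change in $q_k(x)$. The value $\tilde m_x$ is uniform modulo $P$, and it changes by $O(1)$, by an amount independent of the offsets $r_j$. Hence
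$$\mathbb E\,\Delta_k(x)=O(1/g_k)\qquad(0\le k\le K+1).\tag{10}$$

The list lengths of adders off the path do not change. For an adder $(v,k)$ on the path, put
$$Y=\sum_x\big(\Delta_k(x)+d_k\Delta_{k+1}(x)\big),$$
where $x$ ranges over the path nodes $0$, $\lfloor h_k/2\rfloor$ and $h_k$ levels below $v$. By (10), $\mathbb EY=O(1/g_k)$.

The lengths of all the adder's input and output lists change by $O(Yg_k)$ units in total. Call the adder *active* if $Y>0$.

**Computing the matchings.** For each active adder, compute the old and new matchings of that adder and of the at most two adders that receive its outputs. This includes decoding the labels they depend on, starting from the known labels and spills on the path. By (2), the time is
$$O(d_{k+1}^4)=O(d_k^8)=O(g_k).$$

If $(z,K)$ is active, also compute the old and new page matchings, and the new page table if one is kept. This takes $O(d^{30})=O(g_K)$ time.

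Since $\Pr[Y>0]=O(1/g_k)$, the expected time is $O(1)$ per adder on the path.

**Counting the moves.** A unit changes position only for one of the following six reasons.

1. *Its chunk is rematched within an adder.* Condition on the offsets $r_j$. Lemma 3 gives $O(Yh_k)$ rematched chunks in expectation. Overall this is $O(h_k)$ expected units per adder on the path.

2. *Its page moves.* The default placements, and the item and slot sets of the page matching, change by $O(\Delta_{K+1}(j)+\Delta_{K+1}(z))$ elements. By Lemma 3 and (10), this moves $O(H)$ expected units.

3. *It belongs to a list $\mathsf D_k(z)$ that shifts in the body.* This requires $\Delta_{k+1}(z)>0$ and moves fewer than $g_{k+1}$ units. The expectation is $O(1)$ for each $k$.

4. *It is a filler that is evicted, returns home, or changes its list position.* For an adder, these fillers lie between the old and new eviction boundaries, or between the old and new ends of the carry list, or in the digit list. The digit list shifts only if the carry length changes, and then $Y\ge d_k$. So there are $O(Yg_k)$ such fillers, which is $O(1)$ in expectation. Each record on the path contributes $O(1)$ more.

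5. *Step 3 cuts the child differently.* Number the $\tilde m_j$ units from zero. Unit $x$ lies in $\mathsf D_k(j)$, at offset $x\bmod g_{k+1}$, exactly when
$$g_{k+1}q_{k+1}(j)\le x<g_kq_k(j).$$
So at most $\sum_{k\le K+1}g_k\Delta_k(j)$ units are affected, which is $O(K)$ in expectation. Any adder that gains or loses such a unit is active. If a page appears or disappears, then $(z,K)$ is active.

6. *The permutation of Step 1 changes.* This affects $O(1)$ units. Each of their old and new permuted positions either is fast, or is created or removed at the end of the child tape and so is covered by case 5.

In every case, the old and new positions are given by the matchings computed above or by an $O(1)$-time formula or lookup. The moves can therefore be listed in time proportional to their number.

For each $k$, the path contains $H/h_k$ adders. The total expected work, including the $H$ new records, is
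$$O(H+K)+\sum_{k=0}^K\frac H{h_k}\cdot O(h_k)=O(HK)=O(H\log H).\qquad∎$$

## 6. Proof of Proposition 4

Pack the units of the main tape into words, and merge it with the auxiliary tape using a tabulated adapter. Store the root's label and spill, the two tape lengths, a pointer to the trie, and the parameters in $O(1)$ further words. The two lengths change by $O(1)$ words per update, amortized, so this adapter costs $O(\log B)$.

**Space.** The main tape has $um_{\rm root}$ bits. By (1) and (9), the auxiliary tape has at most $n_H\log(1/\lambda^*)+s_{\rm root}$ bits. By (6), the total is at most
$$\Phi_{\lambda^*}(V,n_L)+n_H\log(1/\lambda^*)+O(w)=\Phi_{\lambda^*}(V,n)+O(w).$$

**Tables.** Every table is indexed by $O(1)$ labels and $O(1)$ integers of size $B^{O(1)}$. The weights $N_v$ have $B^{O(1)}$ bits and can be computed exactly. All tables, random orders and scratch space therefore fit in $A(B)$ bits, and can be prepared in time polynomial in $A(B)$.

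**Time.** The positions submitted to a layer for translation depend only on the operation sequence, on $\theta$, and on the random bits of the layers below. They are thus independent of that layer's $\xi$, and Lemma 10 applies.

Each upper layer multiplies the expected number of accesses by at most $1+1/d\le1+1/w$. Over all layers this is a constant factor. So an access to a tape with $i$ layers above it costs $O(i+1)$ expected time.

- In (b), there are $O(1)$ layers, all of them lower. Lemmas 5 and 8 give time $O(\log B)$.

- In (c), there are $O(\log B)$ layers. Each does $O(\log B)$ own work, at cost $O(\log B)$ per access. The time is $O(\log^3B)$, and no randomness is used.

- In (a), the cell and the lower layers make $O(\log B)$ expected accesses, each of cost $O(\log\log B)$. The $i$-th upper layer from the top has height $H_i=O((241/242)^i\log B)$. By Lemma 11, the upper layers cost
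$$\sum_iO\big((i+1)\,H_i\log H_i\big)=O(\log B\log\log B).$$

The same sums bound the downward walk, which reads one record per level. This proves Proposition 4, and with it Theorems 1 and 2. ∎

## References

1. A. Berger, W. Kuszmaul, A. Polak, J. Tidor, N. Wein. Memoryless worker-task assignment with polylogarithmic switching cost. ICALP 2022.
2. P. Bille, P. H. Cording, I. L. Gørtz, F. R. Skjoldjensen, H. W. Vildhøj, S. Vind. Dynamic relative compression, dynamic partial sums, and substring concatenation. arXiv:1504.07851, Theorem 2.
3. I. D'Ambrosio. Always-correct succinct dynamic fusion nodes are impossible. arXiv:2609.27945.
4. G. M. Domingues. Achieving optimal redundancy for small dynamic rank/select dictionaries. arXiv:2610.01853.
5. M. Fredman, M. Saks. The cell probe complexity of dynamic data structures. STOC 1989.
6. K. A. S. Immink. A practical method for approaching the channel capacity of constrained channels. IEEE Transactions on Information Theory, 1997.
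7. W. Kuszmaul, J. Liang, R. Zhou. Succinct dynamic rank/select: bypassing the tree-structure bottleneck. SODA 2026. arXiv:2510.19175.
8. T. Li, J. Liang, H. Yu, R. Zhou. Dynamic "succincter". FOCS 2023. arXiv:2309.12950.
9. T. Li, J. Liang, H. Yu, R. Zhou. Tight cell-probe lower bounds for dynamic succinct dictionaries. FOCS 2023. arXiv:2306.02253.
10. T. Li, J. Liang, H. Yu, R. Zhou. Dynamic dictionary with subconstant wasted bits per key. SODA 2024. arXiv:2310.20536.
11. M. Pătraşcu. Succincter. FOCS 2008.
12. M. Pătraşcu, M. Thorup. Dynamic integer sets with optimal rank, select, and predecessor search. FOCS 2014. arXiv:1408.3045.
13. G. E. Pibiri, R. Venturini. Succinct dynamic ordered sets with random access. arXiv:2003.11835.
14. D. E. Willard. Log-logarithmic worst-case range queries are possible in space Θ(N). Information Processing Letters, 1983.
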